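\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\cof}{\mathop{\rm cof}\nolimits}
\newcommand{\diag}{\mathop{\rm diag}\nolimits}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Sym}{\mathcal S}
\newcommand{\E}{\mathcal E}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Explicit characterization of the quasiconvex quadratic forms of three-dimensional linear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an explicit formula for all strongly elliptic elasticity tensors in three dimensions, with no assumption of material symmetry. Such a tensor is either polyconvex, or is the sum of a polyconvex tensor and one extremal, which in a suitable basis is built from Heron's formula and the angles of a hyperbolic triangle. We also determine all quadratic forms that are quasiconvex on divergence-free stress fields. Up to a change of basis exactly two of them are nonconvex extremals, and the whole cone is described by linear matrix inequalities.
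\end{abstract}

\section{Introduction}
\label{sec:intro}

Quasiconvexity was introduced by Morrey \cite{Mor} in 1952, and the stronger condition of polyconvexity by Ball \cite{Ball} in 1977. A quadratic form on $N\times n$ matrices is quasiconvex exactly when it is nonnegative on matrices of rank one \cite{VH}, and polyconvex exactly when it is convex up to a null-Lagrangian. By a theorem of Terpstra \cite{Ter} the two classes agree if $\min(N,n)\leq2$ and differ otherwise. Thus in the plane one can write down every quasiconvex quadratic form, and the problem is to do the same in three dimensions. The question matters in applications because these forms, and best of all the extremal ones, are the input of the translation method for bounding the moduli of composites \cite{Mil90,Mil02} and the volume of an inclusion \cite{KM}.

Harutyunyan and Milton \cite{HM1} proved that a particular non-polyconvex form, which as a biquadratic polynomial goes back to Choi and Lam \cite{CL}, is extremal. They proposed to reach an explicit characterization of quasiconvex quadratic forms by finding all extremals. Criteria for extremality in terms of the determinant of the acoustic tensor followed in \cite{HM2,HH}. For elasticity tensors, Harutyunyan and Amirkhanyan \cite{HA} recently showed that quasiconvexity implies polyconvexity under orthotropic symmetry, and found a one-parameter family of non-polyconvex extremals with trigonal symmetry. Here we obtain the characterization for general elasticity tensors, with all 21 constants, both for energies of the strain and for complementary energies of the stress.

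Let $\Sym$ be the space of real symmetric $3\times3$ matrices, with $A:B=\Tr(AB)$. We use the same letter for a quadratic form and its bilinear form, and $f\geq f'$ means that $f-f'$ is convex. Put $a\odot b=\frac12(a\otimes b+b\otimes a)$. Matrices of this form are called \emph{compatible}. They are exactly the $e\in\Sym$ whose middle eigenvalue $\lambda_2(e)$ is zero, and
\begin{equation}
\label{cof}
\cof(a\odot b)=-\tfrac14(a\times b)\otimes(a\times b).
\end{equation}

\begin{Definition}
A quadratic form $f$ on $\Sym$ is quasiconvex if $f(a\odot b)\geq0$ for all $a,b\in\mathbb R^3$, and strongly elliptic if the inequality is strict for $a,b\neq0$. It is polyconvex if $f(e)+B:\cof e$ is convex for some $B\geq0$. A quadratic form $Q$ on $\Sym$ is div-quasiconvex if $Q(\sigma)\geq0$ whenever $\det\sigma=0$.
\end{Definition}

The first three notions are the usual ones for the function $f(\frac12(\xi+\xi^T))$ of the displacement gradient $\xi$; for polyconvexity see \cite{BKS}. By Parseval's identity, the last one is Jensen's inequality for periodic divergence-free symmetric fields, see \cite{Tar,CMO}.

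\begin{Definition}
A nonzero quasiconvex (or div-quasiconvex) form on $\Sym$ is an extremal if it is not the sum of two linearly independent forms on $\Sym$ of the same kind. Two forms are equivalent if $f(e)=f'(geg^T)$ for some invertible matrix $g$.
\end{Definition}

Equivalence preserves all the properties just defined. No square can be subtracted from a nonconvex extremal without losing quasiconvexity, which is the requirement of Milton \cite{Mil90}.

Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. For $\gamma\in(0,\pi)^3$ and a quadratic form $G$ on $\mathbb R^3$ define
\begin{align}
H(e)&=e_{11}^2+e_{22}^2+e_{33}^2-2e_{11}e_{22}-2e_{22}e_{33}-2e_{33}e_{11},\nonumber\\
\ell_i(e)&=e_{jj}+e_{kk}-e_{ii}-2e_{jk}\cos\gamma_i,\nonumber\\
f_{\gamma,G}(e)&=H(e)+G(\ell_1(e),\ell_2(e),\ell_3(e)).\label{normal}
\end{align}
The form $H$ is the one in Heron's formula, and it is also the diagonal part of the example in \cite{HM1}. We call $\gamma$ \emph{hyperbolic} if $\gamma_1+\gamma_2+\gamma_3<\pi$. For such $\gamma$ we call $G$ \emph{admissible} if $G\geq1$ on the surface
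\begin{equation}
\label{surface}
\Sigma_\gamma=\Big\{x\in\mathbb R^3:\ x_i=\frac{\cos\varphi_i-\cos\gamma_i}{\sin\varphi_i},\quad \varphi_i>0,\quad\varphi_1+\varphi_2+\varphi_3=\pi\Big\}.
\end{equation}
This surface is closed and misses the origin, so admissible forms exist for every hyperbolic $\gamma$. In Section~\ref{sec:strain} we prove our main result:

\begin{Theorem}
\label{th:strain}
\begin{itemize}
\item[(i)] Let $\gamma$ be hyperbolic. Then $f_{\gamma,G}$ is not polyconvex, and the following are equivalent:
\begin{itemize}
\item[(a)] $f_{\gamma,G}$ is quasiconvex,
\item[(b)] $f_{\gamma,G}(a\otimes a)\geq0$ for all $a\in\mathbb R^3$,
\item[(c)] $f_{\gamma,G}(e)+A:\cof e$ is convex for some $A\in\Sym$,
\item[(d)] $G$ is admissible.
\end{itemize}
\item[(ii)] A quadratic form $f$ on $\Sym$ is strongly elliptic if and only if
$$f(e)=f_0(e)-B:\cof e,$$
where $B$ is positive definite, $f_0(a\otimes a)>0$ for $a\neq0$, and $f_0$ is either convex or equivalent to some $f_{\gamma,G}$ with $\gamma$ hyperbolic.
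\end{itemize}
\end{Theorem}

Condition (c) is a linear matrix inequality, and it can be solved in closed form. Let $e^{(i)}$ be the matrix with zero $i$-th row and column and with
$$e^{(i)}_{jj}=e^{(i)}_{kk}=\cos\gamma_i,\qquad e^{(i)}_{jk}=e^{(i)}_{kj}=1.$$

\begin{Corollary}
\label{co:formula}
Let $\gamma$ be hyperbolic, let $A\in\Sym$, and put $F(e)=H(e)+A:\cof e$. If the $3\times3$ matrix $M_{mn}=F(e^{(m)},e^{(n)})$ is positive definite, then
\begin{equation}
\label{formula}
\sum_{m,n=1}^3(M^{-1})_{mn}F(e^{(m)},e)F(e^{(n)},e)-A:\cof e
\end{equation}
is quasiconvex and not polyconvex. Every strongly elliptic form that is not polyconvex is the sum of a polyconvex form and one form equivalent to a form (\ref{formula}).
\end{Corollary}

An admissible $G$ is \emph{minimal} if no other admissible form satisfies $G'\leq G$. This says that the ellipsoid $\{G<1\}$ is maximal among the ellipsoids centered at the origin that miss $\Sigma_\gamma$.

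\begin{Theorem}
\label{th:extremal}
Let $\gamma$ be hyperbolic and $G$ admissible. Then $f_{\gamma,G}$ is an extremal if and only if $G$ is minimal. Every strongly elliptic form that is not polyconvex is the sum of a polyconvex form and one form equivalent to such an extremal. Every non-polyconvex extremal is a limit of forms equivalent to such extremals.
\end{Theorem}

These theorems give the strongly elliptic forms exactly and the quasiconvex forms as their closure. We do not list the degenerate extremals that occur only as limits, and we do not treat forms that depend on the antisymmetric part of the gradient.

For stress fields there are no nonzero quadratic null-Lagrangians. The classical nonconvex example is Tartar's form $T_1$ below \cite{Tar}, and generalizations of it are used in \cite{BIR}. Put
$$T_1(\sigma)=2\Tr(\sigma^2)-(\Tr\sigma)^2,\qquad T_2(\sigma)=(\Tr\sigma)^2-4(\sigma_{11}\sigma_{22}-\sigma_{12}^2).$$
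Both are restrictions of Milton's form $\Tr(X^2)+\Tr(X^TX)-(\Tr X)^2$ on divergence-free matrix fields \cite[page 546]{Mil02}, with $X=\sigma$ and $X=\diag(1,1,-1)\sigma$ respectively. In Section~\ref{sec:stress} we show that nothing else is needed:

\begin{Theorem}
\label{th:stress}
For a quadratic form $Q$ on $\Sym$ the following are equivalent:
\begin{itemize}
\item[(i)] $Q$ is div-quasiconvex,
\item[(ii)] $Q$ is convex, or is the sum of a convex form and one form equivalent to $T_1$ or $T_2$,
\item[(iii)] there exist $A_1,\dots,A_6,B\in\Sym$ such that for all $\sigma\in\Sym$
$$Q(\sigma)\geq\sum_{m=1}^6(A_m:\sigma)^2-4B:\cof\sigma,\qquad 0\leq B\leq\sum_{m=1}^6\cof A_m.$$
\end{itemize}
The nonconvex div-quasiconvex extremals are exactly the forms equivalent to $T_1$ or $T_2$, and these two are not equivalent to each other.
\end{Theorem}

The matrix $\sum\cof A_m$ depends linearly on the convex form $\sum(A_m:\sigma)^2$, so (iii) is a system of linear matrix inequalities. The part of the theorem that leads to $T_1$ concerns ellipsoids of positive definite matrices, and is related to Hildebrand's semidefinite descriptions of separable matrix cones \cite{Hild}.

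\section{Two lemmas on quadratic forms}

Hilbert \cite{Hil} proved that every nonnegative quartic form in three variables is a sum of squares of quadratic forms. We use this in the following well-known form.

\begin{Lemma}
\label{lem:hilbert}
A quadratic form $f$ on $\Sym$ satisfies $f(a\otimes a)\geq0$ for all $a$ if and only if $f(e)+A:\cof e$ is convex for some $A\in\Sym$. If $f(a\otimes a)>0$ for $a\ne0$, this sum can be made positive definite.
\end{Lemma}

\begin{proof}
The map $f\mapsto f(a\otimes a)$ sends a space of dimension 21 onto the space of ternary quartics, of dimension 15. Its kernel is therefore the six-dimensional space of forms $A:\cof e$, and the first claim is Hilbert's theorem. For the second, apply the first to $f-\varepsilon|e|^2$.
\end{proof}

We call a quadratic form $F$ on a Euclidean space \emph{Lorentzian} if it is nondegenerate and has exactly one negative eigenvalue. We write $F^*$ for the form with the inverse matrix, which acts on linear functionals. The set $\{F\leq0\}\setminus\{0\}$ consists of two opposite convex halves.

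\begin{Lemma}
\label{lem:lorentz}
\begin{itemize}
\item[(i)] Let $F$ be Lorentzian and let $\E$ be one of these halves. The linear functionals positive on $\E$ form one component of $\{F^*<0\}$. If $L,L'$ are linearly independent and nonnegative on $\E$, then $F^*(L)\leq0$ and $F^*(L,L')<0$.
\item[(ii)] If $F_0,F_1$ are Lorentzian and $F_0^*\leq F_1^*$, then $F_0\geq F_1$.
\end{itemize}
\end{Lemma}

\begin{proof}
In coordinates where $F=|y|^2-t^2$, part (i) is the Cauchy--Schwarz inequality. For (ii), let $N_t$ be the matrix of $(1-t)F_0^*+tF_1^*$. Its ordered eigenvalues are nondecreasing in $t$ and have the same signs at $t=0$ and $t=1$. Hence $N_t$ is invertible on $[0,1]$, and $\frac{d}{dt}N_t^{-1}=-N_t^{-1}(N_1-N_0)N_t^{-1}\leq0$.
\end{proof}

\section{Quadratic forms of the strain}
\label{sec:strain}

For any $\gamma\in(0,\pi)^3$ the matrices $e^{(i)}$ are compatible and of rank two. They form a basis of the kernel $W$ of the surjective map $\ell=(\ell_1,\ell_2,\ell_3)\colon\Sym\to\mathbb R^3$, and
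\begin{equation}
\label{polar}
H(e^{(i)},e)=-2e_{ii}\cos\gamma_i\qquad\text{for all }e\in\Sym.
\end{equation}
In particular $f_{\gamma,G}(e^{(i)})=0$.

Since $H=(e_{jj}+e_{kk}-e_{ii})^2-4e_{jj}e_{kk}$, the inequality $H(e)<0$ forces the diagonal entries of $e$ to be nonzero and of one sign. By Heron's formula their absolute values are then the squared sides of a nondegenerate triangle, whose area is $\frac14\sqrt{-H(e)}$. Let a triangle have sides $s_i$, opposite angles $\varphi_i$ and area $\frac14$, so that $2s_js_k\sin\varphi_i=1$. By the law of cosines,
\begin{equation}
\label{triangle}
e_{ii}=s_i^2,\quad e_{jk}=\kappa_is_js_k\qquad\Longrightarrow\qquad H(e)=-1,\quad \ell_i(e)=\frac{\cos\varphi_i-\kappa_i\cos\gamma_i}{\sin\varphi_i}.
\end{equation}

The next lemma shows that a single zero of a quasiconvex form restricts the whole set on which the form is negative.

\begin{Lemma}
\label{lem:sign}
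Let $f$ be quasiconvex and $f(e^0)=0$, where $e^0$ is compatible and of rank two, with unit null vector $m$. If $f(e)<0$, then $m\cdot em$ and $\lambda_2(e)$ are nonzero and have the same sign.
\end{Lemma}

\begin{proof}
The function $\lambda_2$ is odd and does not vanish where $f<0$, so we may assume $\lambda_2(e)>0$. Changing the sign of $e^0$ if necessary, we may also assume $f(e,e^0)\leq0$. Then $f(e+te^0)<0$, and hence $\lambda_2(e+te^0)>0$, for all $t\geq0$. Zero is the middle eigenvalue of $e^0$ and is simple, so $\lambda_2(e+te^0)=t\lambda_2(e^0+e/t)\to m\cdot em$ as $t\to\infty$. Thus $m\cdot em\geq0$. The same holds for all matrices near $e$, so the inequality is strict.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{th:strain}(i).}
Suppose that $f_{\gamma,G}+B:\cof e$ is convex with $B\geq0$. Evaluating at $e^{(i)}$ gives $-B_{ii}\sin^2\gamma_i\geq0$, so $B=0$. But two of the angles, say $\gamma_1$ and $\gamma_2$, are acute, and (\ref{polar}) gives $f_{\gamma,G}(e^{(1)}+e^{(2)})=-4\cos\gamma_1\cos\gamma_2<0$. So $f_{\gamma,G}$ is not polyconvex.

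Clearly (a) implies (b), and (b) is equivalent to (c) by Lemma~\ref{lem:hilbert}. Taking all $\kappa_i=1$ in (\ref{triangle}), that is $e=s\otimes s$, shows that (b) implies (d). We prove that (d) implies (a) in three steps.

\medskip\noindent\textbf{Step 1.} \emph{The surface $\Sigma_\gamma$.}
The function $(\cos\varphi-\cos\gamma_i)/\sin\varphi$ has derivative $-(1-\cos\gamma_i\cos\varphi)/\sin^2\varphi<0$ and maps $(0,\pi)$ onto $\mathbb R$. Let $\omega_i$ be its inverse and put $\Phi(x)=\sum_i\omega_i(x_i)$. Then $\Sigma_\gamma=\{\Phi=\pi\}$ is a smooth closed subset of $\mathbb R^3$, and $\Phi(0)=\sum\gamma_i<\pi$. If $G(x)<1$, the segment from $-x$ to $x$ misses $\Sigma_\gamma$. Therefore
\begin{equation}
\label{inside}
G(x)<1\qquad\Longrightarrow\qquad\Phi(x)<\pi\quad\text{and}\quad\Phi(-x)<\pi.
\end{equation}
A vector $x\neq0$ has either two nonzero entries of the same sign or a zero entry. Since $\omega_i(-\infty)=\pi$ and $\omega_i(0)>0$, in both cases $\Phi(tx)>\pi$ for some real $t$. Hence $G$ is positive definite.

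\medskip\noindent\textbf{Step 2.} \emph{Angles attached to a negative value.}
Suppose that $f_{\gamma,G}(e)<0$ for some $e=a\odot b$. Then $H(e)<0$, and after multiplying $e$ by a real number we are in the situation of (\ref{triangle}), with $G(x)<1$ for $x=\ell(e)$. Writing $a_i=s_i\rho_i$ and $b_i=s_i/\rho_i$ we find
\begin{equation}
\label{kappa}
\kappa_i\pm1=\frac{(\rho_j\pm\rho_k)^2}{2\rho_j\rho_k},\qquad\text{so that}\quad\kappa_i^2\geq1.
\end{equation}
Put $\alpha_i=\omega_i(x_i)$, $\beta_i=\omega_i(-x_i)$ and
$$p_i=\frac{\alpha_i-\varphi_i}2\in\Big(-\frac\pi2,\frac\pi2\Big),\qquad r_i=\frac{\beta_i+\varphi_i}2\in(0,\pi),\qquad\delta_i=\frac{\beta_i-\alpha_i}2\in\Big(-\frac\pi2,\frac\pi2\Big).$$
By (\ref{inside}),
\begin{equation}
\label{sums}
p_1+p_2+p_3<0,\qquad r_1+r_2+r_3<\pi.
\end{equation}
The function $\cos\theta-x_i\sin\theta$ equals $\cos\gamma_i$ at $\theta=\alpha_i$ and at $\theta=-\beta_i$, and equals $\kappa_i\cos\gamma_i$ at $\theta=\varphi_i$. The first two values give $x_i=\tan\delta_i$, so the function is $\cos(\theta+\delta_i)/\cos\delta_i$. With $c_i=\cos\gamma_i\cos\delta_i$ we get $c_i=\cos(r_i+p_i)$ and $\kappa_ic_i=\cos(r_i-p_i)$, that is
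\begin{equation}
\label{halfangle}
(\kappa_i-1)c_i=2\sin p_i\sin r_i,\qquad(\kappa_i+1)c_i=2\cos p_i\cos r_i.
\end{equation}
Multiplying these identities gives $\sin2p_i\sin2r_i\geq0$. By (\ref{sums}) some $p_i$ is negative, say $p_1$. Then $r_1\geq\pi/2$, so $r_2,r_3<\pi/2$, and so $p_2,p_3\geq0$. Altogether
\begin{equation}
\label{order}
0\leq p_2+p_3<-p_1<\frac\pi2,\qquad0<r_2+r_3<\pi-r_1\leq\frac\pi2.
\end{equation}

\noindent\textbf{Step 3.} \emph{The contradiction.}
For $i=2,3$ put $P_i=\tan p_i\geq0$ and $R_i=\tan r_i>0$. By (\ref{halfangle}) we have $\kappa_i\neq-1$ for these $i$. Hence the numbers $\tau_i=(\rho_j-\rho_k)/(\rho_j+\rho_k)$ are defined, and $\tau_i^2=P_iR_i$ by (\ref{kappa}) and (\ref{halfangle}). By (\ref{order}) we have $P_2P_3<1$ and $R_2R_3<1$, so $|\tau_2\tau_3|<1$. The identities
$$1+\tau_2\tau_3=\frac{2\rho_1(\rho_3+\rho_2)}{(\rho_1+\rho_2)(\rho_1+\rho_3)},\qquad\tau_2+\tau_3=\frac{2\rho_1(\rho_3-\rho_2)}{(\rho_1+\rho_2)(\rho_1+\rho_3)}$$
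now show that $\kappa_1\neq-1$ and
\begin{equation}
\label{upper}
\frac{\kappa_1-1}{\kappa_1+1}=\Big(\frac{\tau_2+\tau_3}{1+\tau_2\tau_3}\Big)^2\leq\Big(\frac{|\tau_2|+|\tau_3|}{1-|\tau_2\tau_3|}\Big)^2.
\end{equation}
On the other hand $\sin p_1\sin r_1\neq0$, so (\ref{halfangle}) gives first $c_1\neq0$ and then $r_1\neq\pi/2$. By (\ref{halfangle}) and (\ref{order}),
\begin{align*}
\frac{\kappa_1-1}{\kappa_1+1}&=\tan(-p_1)\tan(\pi-r_1)>\tan(p_2+p_3)\tan(r_2+r_3)\\
&=\frac{(P_2+P_3)(R_2+R_3)}{(1-P_2P_3)(1-R_2R_3)}\geq\Big(\frac{|\tau_2|+|\tau_3|}{1-|\tau_2\tau_3|}\Big)^2.
\end{align*}
The last step uses the Cauchy--Schwarz inequality in the numerator and $(1-u)(1-v)\leq(1-\sqrt{uv})^2$ in the denominator. This contradicts (\ref{upper}), so $f_{\gamma,G}$ is quasiconvex.\qed

\bigskip\noindent\textbf{Proof of Theorem~\ref{th:strain}(ii).}
If $f$ has the stated form, then $f_0$ is quasiconvex by part (i). By (\ref{cof}) we get $f(a\odot b)>0$ when $a\times b\neq0$, and for parallel $a,b\ne0$ this holds by assumption. Conversely, let $f$ be strongly elliptic. We again proceed in three steps.

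\medskip\noindent\textbf{Step 1.} \emph{Three zeros with independent null vectors.}
We use the argument behind John's ellipsoid theorem \cite{John}. By (\ref{cof}), the set of $B\geq0$ for which $f+B:\cof e$ is quasiconvex is compact and contains small positive multiples of the identity. Choose $B$ in it with the largest determinant, and put $f_0=f+B:\cof e$. Then $B$ is positive definite and $f_0(a\otimes a)=f(a\otimes a)>0$ for $a\neq0$.

Let $Z$ be the set of pairs of unit vectors with $f_0(a\odot b)=0$. On $Z$ we have $a\times b\neq0$, and we claim that these vectors $a\times b$ span $\mathbb R^3$. If not, they are all orthogonal to some $v\neq0$. Take $D=v\otimes v-\varepsilon B$ with $0<3\varepsilon<v\cdot B^{-1}v$. By (\ref{cof}), $D:\cof(a\odot b)>0$ on $Z$. By compactness $f_0+tD:\cof e$ is then quasiconvex for small $t>0$. But $\Tr(B^{-1}D)>0$, so $\det(B+tD)>\det B$, which is impossible.

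Let $m_1,m_2,m_3$ be three independent vectors $a\times b$ with $(a,b)\in Z$, and take the numbers $m_i\cdot em_j$ as the new entries of $e$. After this equivalence, for each $i$ the form $f_0$ vanishes at a compatible matrix $z^{(i)}$ of rank two whose $i$-th row is zero. If $f_0$ is convex we are done, so assume that it is not.

\medskip\noindent\textbf{Step 2.} \emph{The form $f_0$ is equivalent to some $f_{\gamma,G}$ with $\gamma\in(0,\pi)^3$.}
By Lemma~\ref{lem:sign}, if $f_0(e)<0$ then $e_{11},e_{22},e_{33}$ are nonzero and of one sign. In particular $f_0\geq0$ on each hyperplane $\{e_{ii}=0\}$, and on their intersection $O$. If $o\in O$ and $f_0(o)=0$, then $f_0(o,\cdot)$ vanishes on each of these hyperplanes, and hence on $\Sym$. It follows that
$$h(d)=\min_{o\in O}f_0(\diag(d)+o)$$
is a well-defined quadratic form on $\mathbb R^3$.

The set $\{h<0\}$ is nonempty and lies in the union of the open positive octant and its opposite. So it contains no line, and $h$ is nondegenerate. As $h\geq0$ on the coordinate planes, $h$ is Lorentzian. Lemma~\ref{lem:lorentz}(i), applied to the coordinate functionals, shows that the matrix of $h^*$ has nonpositive diagonal entries and negative off-diagonal entries. A diagonal equivalence multiplies the $d_i$ by arbitrary positive numbers, so we may assume that all the off-diagonal entries equal $-\frac12$. The matrix with these off-diagonal entries and zero diagonal is the inverse of the matrix of $H$, viewed as a Lorentzian form in $d$. Thus $h^*\leq H^*$, and Lemma~\ref{lem:lorentz}(ii) gives $h\geq H$. Hence $f_0-H$ is convex on $\Sym$.

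On the hyperplane $\{e_{ii}=0\}$ we have $H=(e_{jj}-e_{kk})^2$. Since $f_0(z^{(i)})=0$, both $H$ and $f_0-H$ vanish at $z^{(i)}$. So $z^{(i)}_{jj}=z^{(i)}_{kk}$, and as $z^{(i)}$ is indefinite, it is a multiple of $e^{(i)}$ for some $\gamma_i\in(0,\pi)$. The convex form $f_0-H$ therefore has $W$ in its kernel, and equals $G(\ell)$ for some $G$.

\medskip\noindent\textbf{Step 3.} \emph{The angles can be taken hyperbolic.}
First, at most one $\gamma_i$ is a right angle. Indeed, if $\gamma_1=\gamma_2=\pi/2$, then $f_0$ does not depend on $e_{13},e_{23}$. For $e$ near $e^{(3)}$ the upper left $2\times2$ block is indefinite, so these two entries can be changed to make $e$ singular, and then $e$ is compatible. Hence $f_0\geq0$ in a neighborhood of its zero $e^{(3)}$. This makes $f_0$ convex, contrary to our assumption.

Relabel the axes so that $|\cos\gamma_1|$ is the smallest of the three. Reversing the $i$-th axis replaces $\gamma_j,\gamma_k$ by their supplements, so we may assume that $\gamma_2,\gamma_3$ are acute. Then $\gamma_2,\gamma_3\leq\pi-\gamma_1$. Suppose that $\gamma_1+\gamma_2+\gamma_3\geq\pi$, and put
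$$\varphi_1=\gamma_1,\qquad\varphi_2=\arccos(\kappa\cos\gamma_2),\qquad\varphi_3=\arccos(\kappa\cos\gamma_3).$$
At $\kappa=1$ the sum of these angles is at least $\pi$. Increase $\kappa$ until one of $\varphi_2,\varphi_3$ vanishes. At that value the sum is less than $\pi$. So for some $\kappa\geq1$ the $\varphi_i$ are the angles of a nondegenerate triangle. Define $e$ by (\ref{triangle}) with $\kappa_1=1$ and $\kappa_2=\kappa_3=\kappa$. Its last two rows are proportional, and it is either of rank one or indefinite, so it is compatible. But $\ell(e)=0$, so $f_0(e)=-1$. This contradiction shows that $\gamma$ is hyperbolic.\qed

\bigskip\noindent\textbf{Proof of Corollary~\ref{co:formula}.}
Denote the double sum in (\ref{formula}) by $S(e)$. Since $F$ is positive definite on $W$, the minimum of $F$ over $e+W$ is $F(e)-S(e)$. This minimum depends only on $\ell(e)$, and we write it as $-G_A(\ell(e))$. So (\ref{formula}) equals $f_{\gamma,G_A}$. Its value at $a\otimes a$ is $S(a\otimes a)\geq0$, and Theorem~\ref{th:strain}(i) gives the first claim.

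If $f$ is strongly elliptic and not polyconvex, then up to equivalence $f_0=f_{\gamma,G}$ in Theorem~\ref{th:strain}(ii). By Lemma~\ref{lem:hilbert} there is an $A$ for which $F+G(\ell)$ is positive definite. Restricting to $W$ shows that $M$ is positive definite, and minimizing over $e+W$ shows that $G\geq G_A$. Hence $f-f_{\gamma,G_A}=(G-G_A)(\ell)-B:\cof e$ is polyconvex.\qed

\bigskip\noindent\textbf{Proof of Theorem~\ref{th:extremal}.}
If $G'\leq G$ is another admissible form, then $f_{\gamma,G}=f_{\gamma,G'}+(G-G')(\ell)$ is not an extremal. Conversely, let $G$ be minimal and $f_{\gamma,G}=f_1+f_2$ with $f_1,f_2$ quasiconvex. Both summands vanish at each $e^{(i)}$. Near $e^{(i)}$ the compatible matrices form the smooth hypersurface $\{\det e=0\}$, with tangent space $\{e_{ii}=0\}$. Therefore $f_1(e^{(i)},e)=q_ie_{ii}$ for some numbers $q_i$. The symmetry of the bilinear form gives $q_i\cos\gamma_j=q_j\cos\gamma_i$, so $q_i=-2\mu_1\cos\gamma_i$ for some $\mu_1$. By (\ref{polar}), $W$ lies in the kernel of $f_1-\mu_1H$. The same applies to $f_2$, so
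$$f_m=\mu_mH+G_m(\ell),\qquad\mu_1+\mu_2=1,\qquad G_1+G_2=G.$$
Let $\gamma_1,\gamma_2$ be acute. The first two diagonal entries of $e^{(1)}-e^{(2)}$ have opposite signs, so Lemma~\ref{lem:sign} gives $0\leq f_m(e^{(1)}-e^{(2)})=4\mu_m\cos\gamma_1\cos\gamma_2$. Thus $\mu_m\geq0$. Also $G_m\geq\mu_m$ on $\Sigma_\gamma$, by (\ref{triangle}) with $\kappa_i=1$. The form $D=G_1-\mu_1G=\mu_2G-G_2$ therefore satisfies
\begin{equation}
\label{Dbound}
|D(x)|\leq G(x)-1\qquad\text{on }\Sigma_\gamma.
\end{equation}
We must show that $D=0$. Suppose not, and consider two cases.

\smallskip\noindent\textbf{Case 1.} $D$ is semidefinite. Then one of $G\pm D$ is smaller than $G$ and is admissible by (\ref{Dbound}), which contradicts minimality.

\smallskip\noindent\textbf{Case 2.} $D$ is indefinite, so its kernel has dimension at most one. We identify $G$ and $D$ with their matrices. Let $x\in\Sigma_\gamma$ satisfy $G(x)=1$. By (\ref{Dbound}) both $G+D$ and $G-D$ attain their minimum on $\Sigma_\gamma$ at $x$, so $Gx$ and $Dx$ are normal to $\Sigma_\gamma$. As $x\cdot Gx=1$ and $x\cdot Dx=0$, this forces $Dx=0$. Hence there are at most two such points. At each of them the tangent plane is complementary to $\ker D=\mathbb Rx$, so $D$ is nondegenerate on that plane.

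Let $K$ be the second order term of the restriction of $G-1$ to $\Sigma_\gamma$ at $x$. By (\ref{Dbound}) both $K+D$ and $K-D$ are positive semidefinite on the tangent plane. A zero of $K$ lies in both their kernels, so $K$ is positive definite. It follows that $\varepsilon|Dy|^2\leq G(y)-1$ on $\Sigma_\gamma$ for some $\varepsilon>0$. Indeed, this holds near the points with $G=1$ because $K$ is positive definite, for large $y$ because $G$ is positive definite, and elsewhere by compactness. So $G(y)-\varepsilon|Dy|^2$ is admissible, which again contradicts minimality.

\smallskip
This proves the first claim. Every admissible $G$ dominates a minimal form, namely one of least trace in the compact set of admissible $G'\leq G$. So the second claim follows from Theorem~\ref{th:strain}(ii).

For the last claim, note that a form vanishing on all compatible matrices is zero, by the proof of Lemma~\ref{lem:hilbert} and (\ref{cof}). Hence the quasiconvex forms for which $f(a\odot b)$ has average one over unit vectors $a,b$ make up a compact convex set $\mathcal C$. Let $\mathcal X$ be the closure of the set of those members of $\mathcal C$ that are squares, forms $-v\cdot(\cof e)v$, or equivalent to extremals $f_{\gamma,G}$. The convex hull of $\mathcal X$ is compact. By the second claim it contains the strongly elliptic members of $\mathcal C$, which are dense, so it equals $\mathcal C$. Every extreme point of $\mathcal C$ thus lies in $\mathcal X$, and limits of forms of the first two kinds are polyconvex.\qed

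\subsection{The special fields of $f_{\gamma,G}$: sharp inequalities}

As in \cite{HM1}, the zeros of a quasiconvex form yield sharp bounds for non-affine boundary data. Put $\psi_i=\frac\pi4-\frac{\gamma_i}2$, and let $a^{(i)},b^{(i)}$ be the vectors whose components with indices $(i,j,k)$ are $(0,\cos\psi_i,\sin\psi_i)$ and $(0,\sin\psi_i,\cos\psi_i)$. Then $2a^{(i)}\odot b^{(i)}=e^{(i)}$. For six arbitrary smooth functions $v_i,w_i$ of one variable, set
$$\underline u(x)=\sum_{i=1}^3\Big(v_i(b^{(i)}\cdot x)a^{(i)}+w_i(a^{(i)}\cdot x)b^{(i)}\Big),\qquad t_i(x)=v_i'(b^{(i)}\cdot x)+w_i'(a^{(i)}\cdot x).$$
The strain of $\underline u$ is $e(\underline u)=\frac12\sum t_ie^{(i)}$. By (\ref{polar}), $f_{\gamma,G}(e(\underline u),e)=J:e$ with $J=-\diag(t_i\cos\gamma_i)$, and $J$ is divergence-free because $t_i$ does not depend on $x_i$.

Let $\gamma$ be hyperbolic and $G$ admissible, let $\Omega$ be a bounded Lipschitz domain with outward normal $n$, and let $u\in H^1(\Omega;\mathbb R^3)$ equal $\underline u$ on $\partial\Omega$. When we expand the energy about $\underline u$, the cross term integrates to zero, and the term quadratic in $u-\underline u$ is nonnegative by quasiconvexity. Hence
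$$\int_\Omega f_{\gamma,G}(e(u))\ud x\geq-\sum_{i=1}^3\cos\gamma_i\int_{\partial\Omega}t_i\,\underline u_i\,n_i\ud S,$$
with equality for $u=\underline u$.

\section{Quadratic forms of the stress}
\label{sec:stress}

We need two more classical facts. By Fenchel's theorem \cite{Fen}, each point in the convex hull of a compact connected subset of $\mathbb R^3$ is a convex combination of at most three of its points. The S-lemma \cite{PT} states that if a quadratic form $\Delta$ takes a negative value, and a quadratic form $Q$ is nonnegative on $\{\Delta\leq0\}$, then $Q+t\Delta$ is convex for some $t\geq0$.

\bigskip\noindent\textbf{Proof of Theorem~\ref{th:stress}.}
Both $T_1$ and $T_2$ have the form $(\Tr\sigma)^2-4\Pi:\cof\sigma$, with $\Pi=I$ and $\Pi=\diag(0,0,1)$ respectively. Replacing $\sigma$ by $g\sigma g^T$ gives $(A:\sigma)^2-4B:\cof\sigma$, where $A=g^Tg$ and $B=(\cof g)^T\Pi\cof g$. Since $0\leq B\leq\cof A$, (ii) implies (iii).

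To see that (iii) implies (i), rotate a singular $\sigma$ to $\diag(s_1,s_2,0)$, so that $B:\cof\sigma=B_{33}s_1s_2$. If $s_1s_2\leq0$ there is nothing to prove. Otherwise we sum over $A=A_m$ the inequality
$$(A_{11}s_1+A_{22}s_2)^2\geq4s_1s_2A_{11}A_{22}\geq4s_1s_2(\cof A)_{33}.$$

We now prove that (i) implies (ii), for nonconvex $Q$. It suffices to treat $Q+\varepsilon|\sigma|^2$ for small $\varepsilon>0$. Indeed, suppose that these forms dominate $T_m(g_\varepsilon\sigma g_\varepsilon^T)$. Taking $\sigma=a\otimes a$, where the latter equals $|g_\varepsilon a|^4$, shows that the $g_\varepsilon$ are bounded. Along a subsequence we get $Q(\sigma)\geq T_m(g\sigma g^T)$. Here $g$ is invertible, since otherwise $g\sigma g^T$ would always be singular and $Q$ would be convex.

So we may assume that $Q$ is nondegenerate, and positive on nonzero singular matrices. As the determinant is odd, every two-dimensional subspace of $\Sym$ contains such a matrix. Hence $Q$ is Lorentzian. Let $\E$ be one half of $\{Q\leq0\}\setminus\{0\}$. It is convex and consists of invertible matrices, which therefore all have the same signature. Replacing $\E$ by $-\E$ if necessary, we are left with two cases.

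\medskip\noindent\textbf{Case 1.} \emph{The matrices in $\E$ are positive definite.}
By Lemma~\ref{lem:lorentz}(i), $Q^*(n\otimes n)<0$ for $n\neq0$. Lemma~\ref{lem:hilbert} gives $D\in\Sym$ with $Q^*(e)\leq-D:\cof e$, and after a rotation $D$ is diagonal. On the two-dimensional space where only $e_{11}$ and $e_{12}=e_{21}$ are nonzero, the right side equals $D_{33}e_{12}^2$. This space meets a five-dimensional space on which $Q^*$ is positive definite, so $D_{33}>0$. Likewise $D_{11},D_{22}>0$, and after an equivalence $D=I$. Since
$$T_1^*(e)=\tfrac12\big(|e|^2-(\Tr e)^2\big)=-I:\cof e,$$
Lemma~\ref{lem:lorentz}(ii) gives $Q\geq T_1$.

\medskip\noindent\textbf{Case 2.} \emph{The matrices in $\E$ have two positive eigenvalues and one negative eigenvalue.}
We first show that they are all positive definite on one plane. As $\E$ is convex, we can choose a unit eigenvector $\nu(\sigma)$ for the negative eigenvalue continuously on $\E$. Note that $n\cdot\nu(\sigma)\neq0$ whenever $n\neq0$ and $n\cdot\sigma n\leq0$. Put
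$$U=\{n:\ |n|=1,\ \ n\cdot\sigma n\leq0\ \text{ and }\ n\cdot\nu(\sigma)\geq0\ \text{ for some }\sigma\in\E\}.$$
This set is compact. It is connected, being a union of spherical caps each of which meets the connected set $\nu(\E)$. It is disjoint from $-U$: if $n\cdot\sigma n\leq0$ at both ends of a segment in $\E$, then the same holds along the segment, so $n\cdot\nu$ cannot change sign on it.

Suppose that the origin lies in the convex hull of $U$. By Fenchel's theorem, and because $U$ contains no antipodal pair, the origin is a positive combination of three pairwise nonparallel vectors $v_1,v_2,v_3\in U$. The six points $\pm v_i$ lie on a great circle, and along it they belong alternately to $U$ and $-U$. So each of the six arcs between them contains a point $w$ outside $U\cup-U$. The functionals $w\otimes w$ are positive on $\E$, and the functionals $v_i\otimes v_i$ are not. By Lemma~\ref{lem:lorentz}(i), the function $Q^*(n\otimes n)$ on the circle is negative at the six points $w$ and has a zero between any two consecutive ones. It therefore has at least twelve zeros, counted with multiplicity. This is impossible for a nonzero trigonometric polynomial of degree at most four.

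Thus some plane through the origin misses $U\cup-U$, and we rotate it to $\{x_3=0\}$. Then $\Delta(\sigma)=\sigma_{11}\sigma_{22}-\sigma_{12}^2$ is positive on $\pm\E$. By the S-lemma, $P=Q+4t\Delta$ is convex for some $t\geq0$, and $t>0$ because $Q$ is not convex. No semidefinite matrix lies in $\pm\E$, so $Q>0$ on nonzero positive semidefinite matrices. Hence for some $\eta>0$
$$2\sqrt{t\Delta(\sigma)}+\eta\Tr\sigma\leq\sqrt{P(\sigma)}\qquad\text{for all }\sigma\geq0.$$
The left side is concave and positively homogeneous on this cone, and the right side is a seminorm on $\Sym$. By the Hahn--Banach theorem there is an $A\in\Sym$ such that $A:\sigma$ is at least the left side for $\sigma\geq0$, and at most the right side for all $\sigma$. Then $A$ is positive definite and $Q\geq(A:\sigma)^2-4t\Delta$.

Write $A=g^Tg$ with $g$ lower triangular. The substitution $\sigma\mapsto g\sigma g^T$ multiplies $\Delta$ by a positive constant, so after changing $t$ we may assume $A=I$. Now $2\sqrt{t\Delta}\leq\Tr\sigma$ at $\sigma=\diag(1,1,0)$ gives $t\leq1$. Thus $Q\geq tT_2$, and $tT_2$ is equivalent to $T_2$. This proves (ii).

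\medskip
By (ii), a nonconvex extremal is equivalent to $T_1$ or $T_2$. These forms are nonconvex and not equivalent, since $T_1$ is negative only on the two convex cones of definite matrices around $\pm I$, while $T_2(\diag(1,1,-2))<0$. It remains to check that both are extremals. Let $T_m=Q_1+Q_2$ with div-quasiconvex summands, and let $L$ be the symmetric operator of $Q_1$. At a zero $\sigma$ of $T_m$ of rank two, with null vector $n$, the form $Q_1$ attains its minimum on $\{\det\sigma=0\}$. So $L\sigma$ is a multiple of $n\otimes n$. We also use that a symmetric matrix of quadratic forms in $n$ which is always a multiple of $n\otimes n$ is a constant multiple of it, as one sees by comparing entries.

For $T_1$ the matrices $|n|^2I-n\otimes n$ are such zeros, so $L(|n|^2I-n\otimes n)=c\,n\otimes n$ for a constant $c$. These matrices span $\Sym$, so $L$ is determined by $c$.

For $T_2$, let $z=(0,0,1)$, $v=(v_1,v_2,0)$ and $v^\perp=(-v_2,v_1,0)$. For $v\neq0$ and all real $s$, the matrices $v\otimes v-|v|^2z\otimes z+s\,v\odot z$ are such zeros, with null vector $v^\perp$. The matrix $\diag(1,1,0)$ is another, with null vector $z$. Now $L(v\odot z)$ is linear in $v$ and is always a multiple of $v^\perp\otimes v^\perp$, so it vanishes. Also
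$$L(v\otimes v-|v|^2z\otimes z)=c\,v^\perp\otimes v^\perp,\qquad L\diag(1,1,0)=c'z\otimes z,$$
and the symmetry of $L$ gives $c'=-c$. Again $L$ is determined by $c$. In both cases $Q_1$ lies in a one-dimensional space that contains $T_m$, so $T_m$ is an extremal.\qed

\end{document}
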